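\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\boN}{\mathcal{N}}
\newcommand{\boS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}

\title{Compact minimal hypersurfaces in finite volume manifolds with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete non compact manifold of finite volume and pinched
negative curvature, of any dimension at least $3$, contains a compact embedded
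minimal hypersurface, smooth outside a set of codimension $7$. The proof only
needs bounded curvature and thin ends. In hyperbolic manifolds of finite volume
and dimension $3$ to $6$, we obtain connected compact embedded minimal
hypersurfaces of arbitrarily large area. In dimension $3$ their genus is
unbounded.
\end{abstract}

\section{Introduction}

Minimal hypersurfaces of closed manifolds are now known to be abundant. In
dimensions $3$ to $7$ there are always infinitely many \cite{Son1}, and for an
analytic metric there are connected ones of arbitrarily large area \cite{StSu}.

A complete manifold of finite volume contains a minimal hypersurface of finite
area. This is due to Chambers and Liokumovich \cite{ChLi}; see also
\cite{Gro,Mon,Son2,Dey}, and \cite{CDLZZ} for prescribed mean curvature. The
hypersurface need not be compact. In a cusp, an area bound does not prevent a
minimal hypersurface from going to infinity.

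Collin, Hauswirth, Mazet and Rosenberg \cite{CHMR} proved that a finite volume
hyperbolic $3$-manifold contains a \emph{compact} embedded minimal surface (see
also \cite{HuWa} for least area surfaces). Song \cite{Son2} then proved that it
contains infinitely many. To our knowledge this is the best result so far. It
concerns dimension $3$ and constant curvature, and it does not say that the
areas or the genera are unbounded.

We give two existence results. The first holds in every dimension and assumes no
sign on the curvature. Roughly, a manifold has \emph{thin ends} if it has finite
volume, bounded curvature and finitely many ends, whose cross sections have
diameter tending to $0$. The definition is in Section~\ref{sec:ends}.

\begin{thA}
Let $\boN$ be a manifold with thin ends, of dimension $n+1\ge3$. Then $\boN$
contains a compact embedded minimal hypersurface, smooth outside a closed set of
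Hausdorff dimension at most $n-7$.
\end{thA}

\begin{cor}\label{cor:pinched}
The conclusion holds in every complete non compact manifold of finite volume and
dimension at least $3$ whose sectional curvature lies between two negative
constants.
\end{cor}

The second result strengthens Song's theorem in dimension $3$ and extends it to
dimensions $4$, $5$ and $6$.

\begin{thB}
Let $\boN$ be a complete non compact hyperbolic manifold of finite volume and
dimension $3\le n+1\le6$. Then $\boN$ contains connected compact embedded
minimal hypersurfaces of arbitrarily large area.
\end{thB}

For a compact minimal surface in a hyperbolic $3$-manifold, the Gauss equation
gives $|\Sigma|\le-2\pi\chi(\Sigma)$, where $|\Sigma|$ is the area. Hence:

\begin{cor}
A complete non compact hyperbolic $3$-manifold of finite volume contains
connected compact embedded minimal surfaces of arbitrarily large genus
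(orientable or not).
\end{cor}

Theorem B depends on a maximum principle in the cusps, which assumes no area
bound.

\begin{thC}
Let $\boN$ be as in Theorem B and $p\in\N$. All connected compact embedded
minimal hypersurfaces of index at most $p$ lie in one compact subset of $\boN$.
\end{thC}

In dimension $3$, results of this type are in \cite{CHMR,CoGa,MaRo,Son2}. We do
not use the maximum principle without index bound stated in the 2014 version of
\cite{CHMR}.

The proof of Theorem A compares two areas. Consider a slab of height one in an
end, with cross sections of area about $a$ and diameter $\delta$. A minimal
hypersurface that crosses the slab has area at least $ca/\delta$ there. On the
other hand, we show that a mountain pass can be run so that \emph{every} slice
has area at most $Ca$ in the slab. This is the main new point. It builds on the
nested sweep-outs of \cite{ChLi}, which Dey \cite{Dey} adapted to the
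Allen--Cahn energy.

For Theorem B we follow the scheme of Song \cite{Son1,Son2} and Stevens--Sun
\cite{StSu}, and we turn the cusps into cylinders, as in \cite{CHMR}. Besides
Theorem C, the additional ingredient is to let the depth of these cylinders vary
continuously.

Section~\ref{sec:ends} describes the ends. Section~\ref{sec:max} studies minimal
hypersurfaces that enter them and proves Theorem C. Theorem A is proved in
Section~\ref{sec:compact} and Theorem B in Section~\ref{sec:large}.
Section~\ref{sec:examples} contains examples and the cases left open.

\section{The ends of the manifolds $\boN$}\label{sec:ends}

Throughout, $n\ge2$, and compact hypersurfaces have no boundary. The letters
$c,C$ denote positive constants that may change from line to line.

Let $\boN$ be a complete connected non compact $(n+1)$-manifold of finite volume
and bounded sectional curvature. We say that $\boN$ has \emph{thin ends} if
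there is a compact set $K$ such that:
\begin{itemize}
\item $\boN\setminus K$ is a disjoint union of unbounded open sets
$C_1,\dots,C_k$;
\item with $t=\dist(\cdot,K)$, the diameter in $\boN$ of
$T_i(\sigma)=C_i\cap\{t=\sigma\}$ tends to $0$ as $\sigma\to\infty$.
\end{itemize}

A complete non compact manifold of finite volume and pinched negative curvature
has thin ends. Indeed, it is the union of a compact set $K$ and finitely many
quotients of horoballs, with compact horospherical sections \cite{Ebe}. These
sections are the $T_i(\sigma)$, and the flow toward the cusp contracts them
exponentially \cite{HeIH}. So Corollary~\ref{cor:pinched} follows from Theorem
A.

We write $T_i(\sigma,\sigma')=C_i\cap\{\sigma<t<\sigma'\}$ and
$v_i(\sigma)=\vol T_i(\sigma,\sigma+1)$. The function $v_i$ is continuous and
positive, and it tends to $0$ at infinity.

\begin{lem}\label{lem:slab}
There is $\Lambda$, depending only on $n$ and the curvature bound, such that for
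$\sigma$ large and $\sigma\le\sigma_1<\sigma_2\le\sigma+2$,
$$
\Lambda^{-1}(\sigma_2-\sigma_1)v_i(\sigma)\le\vol T_i(\sigma_1,\sigma_2)
\le\Lambda(\sigma_2-\sigma_1)v_i(\sigma).
$$
\end{lem}

\begin{proof}
Since $|\nabla t|=1$ almost everywhere outside $K$, the volume of a slab is the
integral of $a_i(\tau)=\mathcal H^n(T_i(\tau))$. By Laplacian comparison,
$\Delta t\le C$ on $\{t>1\}$ in the sense of distributions. Testing with
functions of $t$ supported in $C_i$ shows that $e^{-C\tau}a_i(\tau)$ agrees
almost everywhere with a non increasing function. Hence
$$
c\,v_i(\sigma+2)\le a_i(\tau)\le C\,v_i(\sigma-1)
\qquad\text{for almost every }\tau\in[\sigma,\sigma+2].
$$
Each point of $T_i(\sigma-1,\sigma+3)$ is within distance $4$ of
$T_i(\sigma-1)$. So this set has diameter at most $9$ when $\sigma$ is large.
Each slab of height one contains a ball of radius $1/2$. By the Bishop--Gromov
inequality, $v_i(\sigma-1)$, $v_i(\sigma)$ and $v_i(\sigma+2)$ are therefore
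comparable.
\end{proof}

When $\boN$ is hyperbolic, we take $C_i=T_i\times(0,\infty)$ with the metric
$dt^2+e^{-2t}g_i$, where $(T_i,g_i)$ is a closed flat manifold. In this case we
also use modified metrics. Fix a smooth positive function $f$ with
$f(t)=e^{-t}$ for $t\le0$, $-1\le f'/f<0$ on $(0,1)$, and $f$ constant on
$[1,\infty)$. For $L\ge0$, let $g_L$ be the hyperbolic metric on $K$ and
$$
g_L=dt^2+f_L(t)^2g_i\quad\text{on }C_i,\qquad f_L(t)=e^{-L}f(t-L).
$$
It is hyperbolic on $\{t\le L\}$ and a product on $\{t\ge L+1\}$. We let
$g_\infty$ be the hyperbolic metric. Since $-1\le\partial_L\log f_L\le0$,
\begin{equation}\label{eq:gL}
e^{-2(L'-L)}g_L\le g_{L'}\le g_L\qquad\text{for }L\le L'<\infty.
\end{equation}
On a $g_L$-minimal hypersurface in $C_i$ we have
$\Delta t=(f_L'/f_L)(n-|\nabla t|^2)$. Looking at the minimum of $t$, we see
that no compact $g_L$-minimal hypersurface is contained in $\{0<t<L+1\}$.

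\section{Minimal hypersurfaces in the ends of $\boN$}\label{sec:max}

\subsection{The area needed to cross a slab}

The next result is the only one of this section used for Theorem A.

\begin{prop}\label{prop:cross}
Let $\boN$ have thin ends. There are $c_0,\delta_0>0$, depending only on $n$ and
the curvature bound, with the following property. Let $\sigma$ be large, and
suppose that all the $T_i(\tau)$, $\sigma<\tau<\sigma+1$, have diameter at most
$\delta\le\delta_0$. If $V$ is a stationary integral $n$-varifold in
$T_i(\sigma,\sigma+1)$ whose support meets each of them, then the mass of $V$ is
at least $c_0v_i(\sigma)/\delta$.
\end{prop}

\begin{proof}
Let $\nu(x,y)=\nu(y,x)$ be the number of geodesics of length less than $2\delta$
from $x$ to $y$. Let $x\in T_i(\sigma+\frac14,\sigma+\frac34)$, and pull back
the metric by $\exp_x$. Near the origin of $T_x\boN$, this metric has bounded
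curvature and its injectivity radius is bounded below in terms of the curvature
bound.

For $\delta_0$ small, $V$ lifts to a stationary integral varifold in the ball of
radius $2\delta$ of $T_x\boN$. Since $\spt V$ meets the level of $x$, the
support of the lift contains a point within distance $\delta$ of the origin. The
monotonicity formula at that point gives
$$
\int\nu(x,y)\,d\|V\|(y)\ge c\,\delta^n .
$$
On the other hand, $\int_{\boN}\nu(x,y)\,dx$ is the volume of the ball of radius
$2\delta$ in $T_y\boN$ for the pulled back metric. So it is at most
$C\delta^{n+1}$. We integrate the last inequality in $x$ and use
Lemma~\ref{lem:slab}:
$$
C\delta^{n+1}\,\|V\|\big(T_i(\sigma,\sigma+1)\big)\ge
c\,\delta^n\frac{v_i(\sigma)}{2\Lambda}.\qedhere
$$
\end{proof}

\subsection{Limits of hypersurfaces of bounded index}

In the rest of this section $3\le n+1\le6$. We use the following known result
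\cite{FC,ChoLi,CLMS,Maz}; see \cite[Appendix A]{ChGi} for a summary.

\begin{thm}\label{th:euclid}
Let $\Sigma$ be a complete connected $2$-sided immersed minimal hypersurface of
$\R^{n+1}$, $3\le n+1\le6$. If $\Sigma$ is stable, it is a hyperplane. If
$\Sigma$ has finite index, it has finite total curvature, and so its intrinsic
balls of radius $R$ about a given point have area $O(R^n)$.
\end{thm}

Consider connected compact embedded minimal hypersurfaces $\Sigma_j\subset M_j$
of index at most $p$. We assume that, within distance $1$ of $\Sigma_j$, the
injectivity radius of $M_j$ is bounded below and the curvature and its
derivatives are bounded, uniformly in $j$. Being embedded, $\Sigma_j$ is
$2$-sided in every small ball of $M_j$. We pass to subsequences freely. Our aim
is a local area bound. The method is adapted from Chodosh, Ketover and Maximo
\cite{CKM}.

Let $d$ be the intrinsic distance of $\Sigma_j$, $B(y,r)$ an intrinsic ball, and
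$A$ the second fundamental form. Let $\Theta_j(y,r)$ be $|B(y,r)|$ divided by
the volume of the ball of radius $r$ in $\R^n$. If $\rho$ is the ambient
distance to $y$, then $\rho\le d(\cdot,y)$. So, for almost every $r$ less than a
fixed $r_0\le1$,
\begin{equation}\label{eq:mono}
(n-Cr^2)|B(y,r)|\le\int_{B(y,r)}\tfrac12\Delta\rho^2
=\int_{\partial B(y,r)}\rho\,\langle\nabla\rho,\nabla d\rangle
\le r\frac{d}{dr}|B(y,r)|.
\end{equation}
Thus $e^{Cr}\Theta_j(y,r)$ is non decreasing on $(0,r_0]$. It tends to $1$ as
$r\to0$.

\begin{lem}\label{lem:curv}
Along a subsequence, there are non empty sets $P_j\subset\Sigma_j$ of at most
$p+1$ points such that $|A|\min(1,d(\cdot,P_j))\le C$.
\end{lem}

\begin{proof}
Start with one arbitrary point. If the estimate fails, let $y_j$ maximize its
left hand side, and put $\lambda_j=|A|(y_j)$. Then $|A|\le2\lambda_j$ on
$B(y_j,R/\lambda_j)$, for each $R$ and large $j$. After scaling by $\lambda_j$,
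the $(\Sigma_j,y_j)$ converge to a complete $2$-sided non flat minimal immersion
in $\R^{n+1}$. By Theorem~\ref{th:euclid}, $B(y_j,R/\lambda_j)$ is unstable for
some fixed $R$. We add $y_j$ to $P_j$ and repeat.

Let $(y_j',\lambda_j')$ come from an earlier step. Then
$\lambda_jd(y_j,y_j')\to\infty$. Also $\lambda_j'd(y_j,y_j')\to\infty$, since
otherwise $\lambda_j\le2\lambda_j'$ and $\lambda_jd(y_j,y_j')$ would be bounded
along a subsequence. So the unstable balls are disjoint, and there are at most
$p$ steps.
\end{proof}

\begin{lem}\label{lem:limit}
Let $r_j\le r_0$ be such that $\sup_y\Theta_j(y,r_j)$ is bounded, and let
$y_j\in\Sigma_j$. Scale by $1/r_j$, and assume that $(M_j,y_j)$ then converges
smoothly to a complete manifold $M_\infty$. Then a subsequence of
$(\Sigma_j,d,y_j)$ converges in the pointed Gromov--Hausdorff sense to a length
space $X$. The convergence is smooth away from the finite set $P$ of limits of
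points of $P_j$, and areas of balls converge.

The space $X$ is obtained by gluing, at points of $P$, finitely many complete
connected smooth minimal immersions in $M_\infty$ of finite index. We call them
the sheets of $X$.
\end{lem}

\begin{proof}
After scaling, \eqref{eq:mono} gives $cr^n\le|B(y,r)|\le Cr^n$ for all $y$ and
$r\le1$. The usual packing argument gives a proper limit $X$.
Lemma~\ref{lem:curv} gives smooth convergence of the immersions away from $P$,
and the upper bound shows that no area concentrates at $P$.

Let $q\in P$. Since $X\setminus P$ has index at most $p$, it is stable in a
punctured neighborhood of $q$. There it is $2$-sided and $|A|\le C/d$, where
$d=d(\cdot,q)$. So blow-ups of $X$ at $q$ subconverge, smoothly away from $q$,
to a stable minimal immersion $x$ in $\R^{n+1}$. By monotonicity, its area
ratio at $q$ is constant. Equality in the Euclidean version of \eqref{eq:mono}
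gives $x=d\,\nabla d$. So the blow-up is a cone with compact smooth link, and it
is flat by Simons' theorem \cite{Sim}.

It follows that $d|A|\to0$, $\rho/d\to1$ and $|\nabla\rho|\to1$ at $q$. A
punctured neighborhood of $q$ is then a finite union of products
$\Gamma\times(0,r)$. After scaling, the slices $\Gamma\times\{\rho\}$ are $C^1$
close to coverings of equators. These coverings have degree one. For $n\ge3$
this is because the equator is simply connected. For $n=2$ it is because the
slices are limits of simple closed curves in geodesic spheres of $M_j$.

Each product thus defines a stationary varifold of density one at $q$. By
Allard's theorem it extends to a smooth disk. Finitely many disks pass through
$P$ and $X$ is connected, so there are finitely many sheets. Points have zero
capacity, so each sheet has index at most $p$.
\end{proof}

\begin{prop}\label{prop:area}
There is $r>0$ such that $\sup_y\Theta_j(y,r)$ is bounded along a subsequence.
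\end{prop}

\begin{proof}
Put $\theta_j(r)=\max_{q\in P_j}\Theta_j(q,r)$. For $3r\le r_0$,
\begin{equation}\label{eq:theta}
\sup_y\Theta_j(y,r)\le C\theta_j(3r).
\end{equation}
Indeed, if $d(y,P_j)\ge2r$, Lemma~\ref{lem:curv} and Bishop's inequality bound
$\Theta_j(y,r)$. Otherwise $B(y,r)\subset B(q,3r)$ for some $q\in P_j$.

Suppose the proposition fails. Then $\theta_j(r)\to\infty$ for each $r$. For
$Q\in\N+\frac12$, $Q>1$, let $r_j(Q)$ be the least radius at which
$\theta_j=Q$. It tends to $0$. By \eqref{eq:theta}, Lemma~\ref{lem:limit}
applies at the scale $r_j(Q)/3$, based at each point of $P_j$, with
$M_\infty=\R^{n+1}$. The sheets are $2$-sided, so they have Euclidean area
growth by Theorem~\ref{th:euclid}. Hence there is $Q'\in\N+\frac12$ with
$\limsup_j\theta_j(Rr_j(Q))\le Q'-1$ for every $R$. By monotonicity,
\begin{equation}\label{eq:scales}
r_j(Q')/r_j(Q)\to\infty.
\end{equation}

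Now take the limit $(X,q)$ based at a point realizing $\theta_j(r_j(Q))=Q$.
Since $Q$ is not an integer, $X$ is not a union of hyperplanes glued only at
$q$. So one of the following holds.
\begin{enumerate}
\item[(i)] $P\ne\{q\}$. Then the distance between two points of $P_j$ is
comparable to $r_j(Q)$.
\item[(ii)] Some sheet is not flat. Then it has a compact unstable domain
disjoint from $P$. So $\Sigma_j$ has an unstable domain on which $d(\cdot,P_j)$
is comparable to $r_j(Q)$.
\end{enumerate}
By iterating $Q\mapsto Q'$ we get as many scales as we wish, separated as in
\eqref{eq:scales}. Case (i) occurs for at most $(p+1)^2$ of them. Case (ii)
occurs for at most $p$ of them, because the unstable domains are disjoint. This
is a contradiction.
\end{proof}

\subsection{The maximum principle}

We prove Theorem C for all the metrics $g_L$ at once.

\begin{thC}
Let $\boN$ be as in Theorem B and $p\in\N$. There is $R(p)$ such that, for every
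$L\in[0,\infty]$, every connected compact embedded $g_L$-minimal hypersurface in
$\{t<L+1\}$ of index at most $p$ lies in $\{t\le R(p)\}$.
\end{thC}

\begin{proof}
Otherwise there are such hypersurfaces $\Sigma_j$, for metrics $g_{L_j}$, on
which the maximum $t_j$ of $t$ tends to infinity. We may assume it is attained
at a point $y_j$ of a fixed cusp $T\times(0,\infty)$. Scale by
$1/f_{L_j}(t_j)$. The geometry is then uniformly bounded near $\Sigma_j$, and
the ambient manifolds based at $y_j$ converge to the product $T\times\R$. We
measure height from the level of $y_j$, so $\Sigma_j$ has no point of positive
height.

Proposition~\ref{prop:area} and Lemma~\ref{lem:limit} give a limit $X$. It is
mapped into $T\times(-\infty,0]$ and touches $T\times\{0\}$. The height is
harmonic on each sheet and $X$ is connected. By the strong maximum principle,
each sheet is a covering of $T\times\{0\}$.

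We claim these coverings have degree one. Let $F\subset T$ be the finite set of
limits of the projections of the points of $P_j$ in this cusp. If the claim
fails, a loop $\gamma$ in $T\setminus F$ lifts to a path with distinct endpoints
in a sheet. For large $j$, it then lifts to a path $\gamma_j$ in $\Sigma_j$ with
distinct endpoints, whose height tends to $0$.

By Lemma~\ref{lem:curv}, the curvature of $\Sigma_j$ is uniformly bounded in a
fixed ambient neighborhood of $\gamma\times\{0\}$. Since $\Sigma_j$ has no point
of positive height, there is $\eta>0$ such that, for large $j$, it is transverse
to the vertical lines along $\gamma\times[-\eta,0]$. As $\Sigma_j$ is embedded,
the number of its points vertically above $\gamma_j(\tau)$ is finite and
independent of $\tau$. The endpoints of $\gamma_j$ lie on the same vertical
line, so they coincide. This contradiction proves the claim.

Hence $X$ is compact, and the scaled $\Sigma_j$ have bounded diameter. For large
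$j$ they lie in $\{0<t<L_j+1\}$, which we excluded in Section~\ref{sec:ends}.
\end{proof}

\section{Existence of a compact embedded minimal hypersurface}
\label{sec:compact}

Theorem A will follow from a statement about compact domains, in which curvature
plays no role. For a small geodesic ball $B$, let $I(B)>0$ be the least relative
perimeter of a subset of $B$ with half its volume.

\begin{prop}\label{prop:local}
Let $M$ be a compact Riemannian $(n+1)$-manifold with smooth boundary. Let
$s:M\to[0,\infty)$ be Lipschitz with $|\nabla s|\le1$, and let $B$ be a small
ball with $B\subset\{s=0\}\subset\Int M$. Assume that, for some $\alpha>0$,
\begin{equation}\label{eq:alpha}
\vol\{\sigma<s<\sigma'\}\le\alpha(\sigma'-\sigma)
\qquad\text{for all }0\le\sigma<\sigma'.
\end{equation}
Then there is a stationary integral $n$-varifold $V$ in $\Int M$ such that
$$
\|V\|(\{s>0\})\le8\alpha,\qquad\|V\|(\{s=0\})\ge I(B)-8\alpha .
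$$
Its support is a smooth embedded minimal hypersurface outside a closed set of
Hausdorff dimension at most $n-7$.
\end{prop}

\subsection{The Allen--Cahn mountain pass}

Let $W$ be a smooth even function, equal to $(1-u^2)^2/4$ on $[-2,2]$, with
$W'>0$ on $(1,\infty)$, and quadratic near infinity. For $\eps>0$ and
$u\in H^1(M)$, put
$$
E(u)=\int_Me_\eps(u),\qquad e_\eps(u)=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps .
$$
Let $c_\eps$ be the infimum of $\max E$ over the continuous paths in $H^1(M)$
from $-1$ to $1$. Truncation does not increase $E$, so we only consider
functions with values in $[-1,1]$. We use three known facts.

\begin{enumerate}
\item[(F1)] With $\kappa=\int_{-1}^1\sqrt{2W}=2\sqrt2/3$,
$$
\kappa I(B)\le\liminf_{\eps\to0}c_\eps\le\limsup_{\eps\to0}c_\eps<\infty .
$$
For the lower bound, each path contains a function of mean zero on $B$, and one
applies the Modica--Mortola theorem \cite{Mod} in $B$. For the upper bound, embed
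$M$ in a closed manifold and restrict the paths of \cite{Gua}.

\item[(F2)] The functional $E$ is $C^2$, satisfies the Palais--Smale condition
and has Fredholm Hessian. So the mountain pass theorem with location and index
applies (\cite[Chapters 10 and 11]{Gho}, \cite{FaGh}; see also \cite{Gua}). It
says that if $c_\eps>0$ and $\gamma_j$ are paths from $-1$ to $1$ with
$\max_{\gamma_j}E\to c_\eps$, then there is a critical point of energy $c_\eps$
and index at most $1$ which is an $H^1$ limit of points on a subsequence of the
$\gamma_j$.

\item[(F3)] Let $u_\eps$ be critical points with $|u_\eps|\le1$, bounded energy
and bounded index, where $\eps\to0$. Along a subsequence, the measures
$e_\eps(u_\eps)\,d\!\vol$ converge in $\Int M$ to $\kappa\|V\|$. Here $V$ is a
stationary integral varifold whose support has the regularity stated in
Proposition~\ref{prop:local}. This interior result is due to
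Hutchinson--Tonegawa, Tonegawa--Wickramasekera and Guaraco
\cite{HuTo,ToWi,Gua}.
\end{enumerate}

Write $u\vee v=\max(u,v)$ and $u\wedge v=\min(u,v)$. These operations are
continuous in $H^1$, and almost everywhere
\begin{equation}\label{eq:lattice}
e_\eps(u\vee v)+e_\eps(u\wedge v)=e_\eps(u)+e_\eps(v).
\end{equation}
For $u_-\le u_+$, let $[u_-,u_+]$ be the set of $H^1$ functions between $u_-$
and $u_+$. By the direct method, $E$ has a minimizer $v$ on this set. It
satisfies
\begin{equation}\label{eq:cut}
E(u\vee v)\le E(u)\ \text{ if }u\ge u_-,\qquad
E(u\wedge v)\le E(u)\ \text{ if }u\le u_+ .
\end{equation}
Indeed $u\wedge v$ is a competitor for $v$ in the first case, $u\vee v$ is one
in the second, and \eqref{eq:lattice} applies.

The next lemma is the nesting principle of \cite{ChLi,Dey}. We include a proof.
A path $\gamma$ is \emph{increasing} if $\gamma(\tau)\le\gamma(\tau')$ for
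$\tau\le\tau'$.

\begin{lem}\label{lem:nested}
For each $\eta>0$ there is an increasing path from $-1$ to $1$ on which
$E<c_\eps+\eta$.
\end{lem}

\begin{proof}
Call a function \emph{reachable} if it is the end of an increasing path from
$-1$ on which $E<c_\eps+\eta$. Take any path from $-1$ to $1$ with
$E<c_\eps+\eta$. Choose points $u_0=-1,\dots,u_m=1$ on it, so close together
that all the functions $z_{i,\tau}=u_i+\tau(u_{i+1}-u_i)^+$, $0\le\tau\le1$,
have energy less than $c_\eps+\eta$.

We construct reachable functions $v_i\ge u_i$ such that $v_i$ minimizes $E$ on
$[u_i,v_i]$. Put $v_0=-1$. Given $v_i$, the path $\tau\mapsto v_i\vee
z_{i,\tau}$ is increasing, and $E(v_i\vee z_{i,\tau})\le E(z_{i,\tau})$ by
\eqref{eq:cut}. So $v_i\vee u_{i+1}$ is reached by some increasing path $\zeta$.
Let $v_{i+1}$ minimize $E$ on $[u_{i+1},v_i\vee u_{i+1}]$. By \eqref{eq:cut},
the path $\zeta\wedge v_{i+1}$ shows that $v_{i+1}$ is reachable. Finally
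$v_m=1$.
\end{proof}

\subsection{Paths with little energy in the ends}

Split the energy as $E=E^-+E^+$, where $E^-$ is the integral over
$\{s\le4\eps\}$ and $E^+$ the integral over $\{s>4\eps\}$. Put
$\beta=3\alpha/2$.

\begin{lem}\label{lem:tail}
For each $\eta>0$ there is a path from $-1$ to $1$ on which $E\le c_\eps+\eta$
and $E^+\le5\beta+\eta$.
\end{lem}

\begin{proof}
We may assume $c_\eps>3\beta$, since otherwise any almost optimal path works.

For $\sigma\ge0$, let $h_\sigma$ equal $-1$ on $\{s\le\sigma\}$, equal $1$ on
$\{s\ge\sigma+2\eps\}$, and be affine in $s$ in between. Its energy density is
at most $3/(4\eps)$. By \eqref{eq:alpha}, $E(h_\sigma)\le\beta$, and
$\sigma\mapsto h_\sigma$ is continuous in $H^1$. For $\sigma\ge\max s$ we have
$h_\sigma=-1$. Put $h=h_0$ and $h'=-h_{2\eps}$. For any $u$, the functions
$u\vee h$ and $u\wedge h'$ equal $1$ and $-1$ respectively on $\{s>4\eps\}$. So
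\eqref{eq:lattice} gives
\begin{equation}\label{eq:cap}
E(u\vee h)\le E^-(u)+\beta,\qquad E(u\wedge h')\le E^-(u)+\beta .
\end{equation}

Let $\gamma:[0,1]\to H^1(M)$ be given by Lemma~\ref{lem:nested}, and put
$b(\tau)=E^-(\gamma(\tau))$. Then $b$ is continuous and $b(0)=b(1)=0$. Finitely
many components of $\{b>c_\eps-3\beta\}$ meet the compact set
$\{b\ge c_\eps-2\beta\}$. We call them the \emph{high intervals}.

The new path first goes from $-1$ to $h$ through the $h_\sigma$. Outside the
high intervals it follows $\gamma(\tau)\vee h$, which ends at $1$. There
$E^+=0$, and $E\le c_\eps$ by \eqref{eq:cap}.

Let $(\tau_1,\tau_2)$ be a high interval and $u_i=\gamma(\tau_i)$. Then
$u_1\le u_2$ and $E^-(u_i)=c_\eps-3\beta$. It remains to join $u_1\vee h$ to
$u_2\vee h$. Choose minimizers
$$
v\ \text{ of $E$ on }[u_1,\,u_1\vee h],\qquad
w\ \text{ of $E$ on }[u_2\wedge h',\,u_2\vee v].
$$
Comparing them with $u_1\vee h$ and $u_2\wedge h'$, and using \eqref{eq:cap}, we
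get $E(v),E(w)\le c_\eps-2\beta$. Comparing them with $v\vee h$ and
$w\wedge h'$, which are also competitors, we get $E^+(v),E^+(w)\le\beta$.

Consider the path
$$
\zeta(\tau)=(\gamma(\tau)\vee v)\wedge w,\qquad\tau_1\le\tau\le\tau_2 .
$$
Since $\gamma$ is increasing, $\gamma(\tau)\ge u_1$ and
$\gamma(\tau)\vee v\le u_2\vee v$. Two applications of \eqref{eq:cut} give
$$
E(\zeta(\tau))\le E(\gamma(\tau)\vee v)\le E(\gamma(\tau))\le c_\eps+\eta .
$$
On a high interval, $E^+(\gamma(\tau))=E(\gamma(\tau))-b(\tau)\le3\beta+\eta$.
So by \eqref{eq:lattice},
$$
E^+(\zeta(\tau))\le E^+(\gamma(\tau))+E^+(v)+E^+(w)\le5\beta+\eta .
$$

The endpoints of $\zeta$ are $z_1=v\wedge w$ and $z_2=w$. We have
$E(z_1)\le E(v)$ by \eqref{eq:cut}. So both satisfy $E\le c_\eps-2\beta$ and
$E^+\le2\beta$. On $\{s\le2\eps\}$ we have $h'=1$, hence $w\ge u_2\ge u_1$, and
therefore $u_i\le z_i\le u_i\vee h$. On $\{s\ge2\eps\}$ we have $h=1$. It
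follows that $z_i\vee h=u_i\vee h$ on all of $M$.

Thus $\sigma\mapsto z_i\vee h_\sigma$ joins $u_i\vee h$ to $z_i$. Along this
path $E\le c_\eps-\beta$ and $E^+\le3\beta$. These two paths and $\zeta$ join
$u_1\vee h$ to $u_2\vee h$ with the required bounds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
For small $\eps$, apply (F2) to the paths of Lemma~\ref{lem:tail}, with
$\eta\to0$. We get a critical point $u_\eps$ of index at most $1$ with
$$
|u_\eps|\le1,\qquad E(u_\eps)=c_\eps,\qquad E^+(u_\eps)\le5\beta .
$$
By (F1) and (F3) there is a limit varifold $V$ with the stated regularity. For
small $\sigma>0$, the set $\{s>\sigma\}$ is open and $\{s\le\sigma\}$ is a
compact subset of $\Int M$. Hence
$$
\kappa\|V\|(\{s>\sigma\})\le5\beta,\qquad
\kappa\|V\|(\{s\le\sigma\})\ge\kappa I(B)-5\beta .
$$
Let $\sigma\to0$, and note that $5\beta/\kappa=45\alpha/(4\sqrt2)<8\alpha$.
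\end{proof}

\subsection{Compactness of the hypersurface}

\begin{proof}[Proof of Theorem A]
Fix a small ball $B\subset\boN$. For small $a>0$, choose $\sigma_i$ with
$v_i(\sigma_i)=a$, for $1\le i\le k$. Then $\sigma_i\to\infty$ as $a\to0$. Put
$s=(t-\sigma_i)^+$ on $C_i$ and $s=0$ on $K$. Let $M$ be a smooth compact domain
with $\{s\le1\}\subset\Int M$ and $M\subset\{s<2\}$. By Lemma~\ref{lem:slab},
\eqref{eq:alpha} holds with $\alpha=k\Lambda a$.

Fix $\delta\le\delta_0$ with $c_0/\delta>8k\Lambda$. Take $a$ so small that
$B\subset\{s=0\}$, that $8\alpha<I(B)$, and that each $T_i(\tau)$ with
$\tau\ge\sigma_i$ has diameter at most $\delta$. Let $V$ be given by
Proposition~\ref{prop:local}. Its support meets $\{s=0\}$. Its mass in
$T_i(\sigma_i,\sigma_i+1)$ is at most $8k\Lambda a<c_0a/\delta$.

By Proposition~\ref{prop:cross}, for each $i$ there is
$\tau_i\in(\sigma_i,\sigma_i+1)$ such that $\spt V$ misses $T_i(\tau_i)$. The
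part of $\spt V$ in $K\cup\bigcup_iT_i(0,\tau_i)$ is therefore non empty,
compact, and open in $\spt V$. It is the required hypersurface.
\end{proof}

\section{Existence of minimal hypersurfaces of large area}\label{sec:large}

In this section $\boN$ is as in Theorem B. Minimal hypersurfaces are connected,
compact and embedded, unless we say otherwise.

\subsection{Stable hypersurfaces}

A \emph{side} of a minimal hypersurface $\Sigma$ is a component of its unit
normal bundle. We write $a(\Sigma)$ for the area of a side. So
$a(\Sigma)=|\Sigma|$ if $\Sigma$ is $2$-sided, and $a(\Sigma)=2|\Sigma|$
otherwise. We call $\Sigma$ \emph{stable} if its sides are stable immersions.

A side is \emph{contracting} if it has a foliated collar whose other leaves have
non zero mean curvature vector pointing toward $\Sigma$. It is \emph{expanding}
if the same holds with the vector pointing away from $\Sigma$. A hypersurface
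with a contracting side is stable. The leaves near an expanding side have
smaller area than that side.

The next lemma is a standard consequence of analyticity (compare \cite{StSu}),
once Theorem C is known.

\begin{lem}\label{lem:finite}
Each side of a minimal hypersurface of $\boN$ is contracting or expanding. For
each $A_0$, there are finitely many stable minimal hypersurfaces of area at most
$A_0$.
\end{lem}

\begin{proof}
Let $\lambda$ be the first eigenvalue of the Jacobi operator on a side of
$\Sigma$, with eigenfunction $\varphi>0$. If $\lambda\ne0$, the normal graphs of
$\tau\varphi$ give the collar. If $\lambda>0$, there is also no other small
minimal graph over the side.

Suppose $\lambda=0$. The analytic implicit function theorem gives graphs
$u_\tau=\tau\varphi+O(\tau^2)$ of mean curvature $\mu(\tau)\varphi$, with $\mu$
analytic. They include all small minimal graphs. If $\mu\not\equiv0$, they give
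the collar, and again there is no other small minimal graph. If $\mu\equiv0$, we
call $\Sigma$ \emph{foliating}. A neighborhood of $\Sigma$ is then filled by
stable minimal hypersurfaces, all foliating and with the same value of $a$.

By Theorem C and \cite{ScSi}, a sequence of stable minimal hypersurfaces of
bounded area has a subsequence converging smoothly to a stable $\Sigma'$. Being
connected and embedded, its terms are eventually graphs over a side of
$\Sigma'$. So either they eventually equal $\Sigma'$, or $\Sigma'$ is foliating.

The union of the foliating hypersurfaces with a given value of $a$ is therefore
open and compact. Since $\boN$ is connected and non compact, it is empty. Both
statements follow.
\end{proof}

\subsection{Widths of manifolds with cylindrical ends}

Let $U$ be a compact connected $(n+1)$-manifold whose boundary is non empty,
minimal and contracting. Attach the product $\partial U\times[0,\infty)$ to $U$.
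Let $\omega_p(U)$ be the $p$-width of the result, that is, the supremum of the
$p$-widths of its compact domains \cite{Son1}. Widths are monotone in the metric
and scale like areas.

\begin{thm}\label{th:cyl}
Let $b$ be the largest area of a component of $\partial U$.
\begin{enumerate}
\item (Song \cite{Son1}) For all $p$, $\omega_{p+1}(U)-\omega_p(U)\ge b$ and
$\omega_p(U)\le pb+C_U\,p^{1/(n+1)}$.
\item (Y. Li \cite[Theorem 5]{Li}, based on \cite{Son1,Zho}; see also
\cite{SoZh}) Suppose that $U$ is a domain with strictly stable boundary in a
closed manifold with a bumpy metric. Then $\omega_p(U)$ is the area of a
$2$-sided, possibly disconnected, minimal hypersurface in $\Int U$ of index at
most $p$.
\end{enumerate}
\end{thm}

We remove the bumpy hypothesis by approximation, as in \cite{Son2,StSu}.

\begin{prop}\label{prop:width}
For any $U$ as above, $\omega_p(U)=\sum_im_i|\Sigma_i|$, where the $\Sigma_i$
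are disjoint minimal hypersurfaces in $\Int U$ of index at most $p$ and the
$m_i$ are positive integers. If $m_i\ge2$, then $\Sigma_i$ is stable. If
$\Sigma_i$ is $1$-sided, then $m_i$ is even.
\end{prop}

\begin{proof}
Let the contracting collar be $\{0\le\psi\le\psi_0\}$, foliated by the levels of
$\psi$. Their mean curvature $H=\operatorname{div}(\nabla\psi/|\nabla\psi|)$ is
zero on $\partial U$ and positive elsewhere. Multiply the metric by
$e^{2\varphi/j}$, where $\varphi$ is smooth and equals $\psi^2$ on the collar.
Then $\partial U$ stays minimal, and $H\ge c_j\psi$ with $c_j>0$. In particular
$\partial U$ is strictly stable.

Extend this metric to a closed manifold and perturb it to a bumpy metric
\cite{Whi}. By the implicit function theorem, we may pull back by a
diffeomorphism close to the identity so that $\partial U$ is still minimal. If
the perturbation is small enough, then $H\ge c_j\psi/2$. We obtain metrics
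converging smoothly to the original one. For each of them, the maximum principle
shows that no minimal hypersurface of $\Int U$ is contained in the collar.

Apply Theorem~\ref{th:cyl}(2) to these metrics. The widths converge to
$\omega_p(U)$, and the number of components is bounded by the monotonicity
formula. By Sharp's theorem \cite{Sha}, each component subconverges with
multiplicity to a minimal hypersurface of index at most $p$, smoothly away from
finitely many points. A limit is not contained in $\partial U$, so it is
disjoint from $\partial U$ by the maximum principle. Two limits do not cross, so
they are equal or disjoint.

If at least two sheets converge to $\Sigma_i$, their normalized difference gives
a positive Jacobi field on its sides \cite{Sha}. So $\Sigma_i$ is stable. If
$\Sigma_i$ were $1$-sided with $m_i$ odd, the middle sheet would be $1$-sided,
which is excluded.
\end{proof}

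\subsection{Proof of Theorem B}

Suppose that all minimal hypersurfaces of $\boN$ have area at most $A_0$. By
Lemma~\ref{lem:finite}, the set $\boS$ of stable ones is finite.

Cut $\boN$ along a disjoint, possibly empty, subfamily of $\boS$ and take the
metric completion. We call a component a \emph{piece} if all its boundary
components are contracting. There are finitely many pieces, and $\boN$ is one of
them. Let $U$ be a piece whose interior is minimal for inclusion. It plays the
role of the core in \cite{Son1}. Let $b$ be the largest area of a component of
$\partial U$, with $b=0$ if $\partial U$ is empty.

\begin{claim}\label{cl:1}
Each minimal hypersurface in $\Int U$ has an expanding side.
\end{claim}

\begin{proof}
Otherwise all its sides are contracting, so it belongs to $\boS$. Cutting $U$
along it gives a smaller piece.
\end{proof}

\begin{claim}\label{cl:2}
Cut $U$ along finitely many disjoint minimal hypersurfaces of $\Int U$, and let
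$Y$ be a component. If $S$ is an expanding component of $\partial Y$, then
$|S|>|S'|$ for every other component $S'$ of $\partial Y$.
\end{claim}

\begin{proof}
Take $L>R(0)$ with $\partial Y\subset\{t<L\}$. With the metric $g_L$,
$Y_L=Y\cap\{t\le L+1\}$ is compact and connected, and its boundary is minimal.
Minimize area in the mod $2$ homology class of $S$ in $Y_L$. The minimizer $Z$
is smooth, and each of its components is a boundary component or lies in the
interior. Since $S$ is expanding, $|Z|<|S|$. So $S$ is not a component of $Z$.

As $Z+S$ bounds a region, an interior component of $Z$ is $2$-sided. It is also
stable, so by Theorem C it lies where the metric is hyperbolic. It has no
expanding side, since it minimizes area. By Claim~\ref{cl:1}, there is no such
component. Hence $Z=\partial Y_L\setminus S$, and $|S'|\le|Z|<|S|$.
\end{proof}

\begin{claim}\label{cl:3}
Each minimal hypersurface $\Sigma\subset\Int U$ satisfies $a(\Sigma)>b$. Any two
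of them intersect.
\end{claim}

\begin{proof}
We first show that all sides of $\Sigma$ are expanding. If not, by
Claim~\ref{cl:1}, $\Sigma$ is $2$-sided with one side of each type, and
$\Sigma\in\boS$. If $\Sigma$ separates $U$, the component on the contracting
side is a smaller piece. If it does not, Claim~\ref{cl:2} gives
$|\Sigma|>|\Sigma|$. Both are impossible.

After cutting along $\Sigma$, each component of $\partial U$ lies in the same
component as some side of $\Sigma$. So $a(\Sigma)>b$ by Claim~\ref{cl:2}. If
$\Sigma$ and $\Sigma'$ were disjoint, we could cut along both. Some component
would have a side of each in its boundary. Claim~\ref{cl:2} would then give
$a(\Sigma)>a(\Sigma')>a(\Sigma)$.
\end{proof}

For $L>R(0)$, let $U_L=U\cap\{t\le L+1\}$ with the metric $g_L$. It is compact
and connected, and its boundary is minimal and contracting. This boundary is non
empty because $\boN$ is non compact. Let $b_L>0$ be the largest area of a
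component of $\partial U_L$. Then $b_L\ge b$, and $b_L\to b$ as $L\to\infty$. By
\eqref{eq:gL}, $L\mapsto\omega_p(U_L)$ is continuous and non increasing.

Let $a_1,\dots,a_m$ be the numbers $a(\Sigma)$, for $\Sigma\in\boS$ contained in
$\Int U$. They are all larger than $b$. Put $D=\bigcup_ia_i\N$.

\begin{claim}\label{cl:4}
There are $p_0$ and a strictly increasing sequence $(w_p)_{p\ge p_0}$ in $D$
such that $w_{p+1}-w_p\ge b$ and $\limsup w_p/p\le b$.
\end{claim}

\begin{proof}
All the $U_L$ contain a fixed ball. So $\omega_p(U_L)\ge cp^{1/(n+1)}$, with $c$
independent of $L$ \cite{Gut}. Choose $p_0$ with $cp_0^{1/(n+1)}>A_0$.

Let $p\ge p_0$ and $L>\max(R(0),R(p))$. By Theorem C, the hypersurfaces given by
Proposition~\ref{prop:width} in $U_L$ are minimal for the hyperbolic metric. By
Claim~\ref{cl:3} there is only one. Its multiplicity is at least $2$, since
$\omega_p(U_L)>A_0$. So it is stable. The multiplicity is even in the $1$-sided
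case, hence $\omega_p(U_L)\in D$.

The set $D$ is discrete and $\omega_p(U_L)$ is continuous in $L$. So
$\omega_p(U_L)$ equals a constant $w_p\in D$ for all large $L$. Applying
Theorem~\ref{th:cyl}(1) with one such $L$, we get $w_{p+1}-w_p\ge b_L$, which is
positive and at least $b$. Finally $w_p\le\omega_p(U_L)$ for every $L>R(0)$. So
$\limsup w_p/p\le b_L$, and we let $L\to\infty$.
\end{proof}

We show that no such sequence exists; compare the arithmetic lemma of
\cite{Son1}. The set $D$ has $O(x)$ elements in $[0,x]$, and $(w_p)$ is strictly
increasing. So $w_p\ge cp$ for large $p$.

Let $a_*=\min a_i$, and choose $\eta>0$ with $a_*\ge b+3\eta$. By recurrence of
the linear flow on $\prod_i\R/a_i\Z$, every interval of some fixed length
contains a number $x$ with $\dist(x,a_i\Z)<\eta$ for all $i$. For such an $x$,
the interval $(x+\eta,x+a_*-\eta)$ misses $D$ and has length at least $b+\eta$.
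For large $p$, $[w_{p_0},w_p]$ therefore contains at least $c'p$ disjoint
intervals of this kind, with $c'>0$.

If $[w_q,w_{q+1}]$ contains $l\ge0$ of them, then $w_{q+1}-w_q\ge b+l\eta$.
Summing over $q$ gives
$$
w_p-w_{p_0}\ge(p-p_0)b+c'\eta\,p .
$$
This contradicts $\limsup w_p/p\le b$, and Theorem B is proved.\qed

\section{Examples and questions}\label{sec:examples}

Theorem A applies to all non compact finite volume manifolds of dimension at
least $3$ covered by a real, complex, quaternionic or octonionic hyperbolic
space. It still applies after any change of the metric on a compact set.

It fails in dimension $2$: as recalled in \cite{CHMR}, the hyperbolic
$3$-punctured sphere $S$ has no simple closed geodesic. Note however that the
proof only needs the diameters of the $T_i(\sigma)$ to be eventually less than a
constant depending on $n$, $k$ and the curvature bound. So the product
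$S\times(\R/\ell\Z)$ contains a compact embedded minimal surface when $\ell$ is
small.

We have proved Theorems B and C only for hyperbolic metrics in dimension at most
$6$. In dimension $7$ the same proofs work, provided the statement of
Theorem~\ref{th:euclid} holds in $\R^7$. Does every manifold with thin ends, of
dimension at least $3$, contain infinitely many compact embedded minimal
hypersurfaces? And in a hyperbolic manifold, do those of large index go
arbitrarily far into the cusps?

\end{document}
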